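\documentclass[a4paper,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathrsfs,hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\harm}{\mathcal H}
\newcommand{\B}{\mathcal B}
\newcommand{\dd}{\mathrm d}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\dist}{dist}

\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{bigcor}[bigthm]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Abelian covers and the shape of a surface]{Abelian covers of Riemannian surfaces: the small eigenvalues determine the metric}
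\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a closed orientable Riemannian surface of genus at least two is determined up to isometry by the eigenvalues near $0$ of its large finite Abelian covers. It is also determined by the germ, at the trivial character, of the lowest eigenvalue of the twisted Laplacian. No curvature or genericity assumption is made. Both statements fail in genus one and in higher dimension.
\end{abstract}

\section{Introduction}

Let $S$ be a closed surface with a Riemannian metric. The spectrum of its Laplace--Beltrami operator does not determine $S$, even when the metric is hyperbolic \cite{Vig,Sun,Bus}. However, $S$ comes with a canonical family of Abelian covers, and analysis on these covers reduces to the study of the Laplacians $\Delta_\omega$ twisted by the characters of $H_1(S,\Z)$.

At large scales, what matters is the lowest eigenvalue $\lambda(\omega)$ of $\Delta_\omega$ near the trivial character. On a hyperbolic surface, it governs the number of closed geodesics in a homology class \cite{KS,PS}. Jakobson, Naud and Soares \cite{JNS} showed that the small eigenvalues of large Abelian covers equidistribute. Flaminio and Ravotti \cite{FR} derived from $\lambda$ both this limit distribution and a complete expansion of the correlations of the horocycle flow on $\Z^d$-covers; see \cite{OP,DNP} for the geodesic flow. A point stressed in \cite{FR} is the geometric meaning of the leading constant, which comes from the periods of harmonic one-forms.

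In this paper, we ask how much of the geometry of $S$ is contained in these data. The Hessian of $\lambda$ at $0$ is the Hodge inner product divided by the area, up to a universal factor. Together with the integral and symplectic structures of the cohomology, it gives the conformal class by Torelli's theorem. This is the closest earlier result known to us. It is due to Colbois, Provenzano and Savo \cite{CPS}, who proved that the lowest eigenvalues at a suitably labelled countable family of characters determine the area and the conformal class. It leaves undetermined the conformal factor, which is an arbitrary function on $S$, and it requires the characters to be labelled. We recover the full metric, and we dispense with the labels.

Related questions have been studied in other settings. The isospectral problem for periodic potentials on flat tori goes back to Eskin, Ralston and Trubowitz \cite{ERT}; see also the survey \cite{Kuc}. Rueckriemen \cite{Rue} recovered quantum graphs from their twisted spectra. Cornelissen and Peyerimhoff \cite{CP} used twisted spectra to compare finite covers of a common orbifold. In arithmetic, a global field is determined by its Dirichlet $L$-series \cite{CdS}.

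\subsection{Abelian covers and twisted Laplacians}

All surfaces below are closed, connected and orientable, and all metrics are smooth. Let $S$ have genus $g$. We denote by $\harm\simeq H^1(S,\R)$ the space of real harmonic one-forms, and by $\Lambda\subset\harm$ the lattice of those with integer periods. For $\omega\in\harm$, set
\[
\dd_\omega=\dd+2\pi i\,\omega\wedge,\qquad \Delta_\omega=\dd_\omega^*\dd_\omega ,
\]
where $\Delta_\omega$ acts on functions, and let $\lambda(\omega)$ be the lowest eigenvalue of $\Delta_\omega$. We call $\lambda$ the \emph{first band function}. It is real analytic near $0$.

For $n\ge1$, let $S_n\to S$ be the \emph{homology cover modulo $n$}, associated with the kernel of $\pi_1(S)\to H_1(S,\Z/n\Z)$. We give it the lifted metric. Decomposing functions under the deck group, we have
\begin{equation}\label{eq:cover}
\Spec(S_n)=\bigcup_{k\in\Lambda}\Spec(\Delta_{k/n}).
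\end{equation}
Objects attached to a second surface $S'$ carry a prime.

\subsection{Rigidity of the first band}

Our first result says that the germ of $\lambda$ at $0$, regarded as a function on an abstract vector space, is a complete invariant of the surface.

\begin{bigthm}\label{thm:A}
Let $S$ and $S'$ be Riemannian surfaces of genus at least $2$. Let $A\colon\harm\to\harm'$ be a linear isomorphism such that
\[
\lambda'(A\omega)=\lambda(\omega)\qquad\text{for all $\omega$ in a neighbourhood of $0$}.
\]
Then there is an isometry $F\colon S'\to S$ such that $F^*=\pm A$.
\end{bigthm}

We do not assume that $A$ preserves the lattices or the intersection forms. The sign cannot be avoided, because $\lambda$ is even. Up to normalization, the Taylor coefficients of $\lambda$ are the asymptotic cumulants of the winding of Brownian motion in $H_1(S,\R)$, so these cumulants determine the metric.

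\subsection{Small eigenvalues of large covers}

In our second result, no identification between the two surfaces is given.

\begin{bigthm}\label{thm:B}
Let $S$ and $S'$ be Riemannian surfaces of genus at least $2$. Assume that, for some $\varepsilon>0$ and infinitely many $n$,
\[
\Spec(S_n)\cap[0,\varepsilon]=\Spec(S'_n)\cap[0,\varepsilon]
\]
as sets. Then $S$ and $S'$ are isometric.
\end{bigthm}

In particular, every isospectral pair of non-isometric surfaces of genus at least $2$ is told apart by all but finitely many of its homology covers. To our knowledge, Theorem~\ref{thm:B} is new even for hyperbolic surfaces. In that case it can be stated in terms of lengths. The \emph{divisibility} of a closed geodesic is the greatest common divisor of the coordinates of its class in $H_1(S,\Z)\simeq\Z^{2g}$; it equals $0$ for the zero class.

\begin{bigcor}\label{cor:C}
A closed orientable hyperbolic surface is determined up to isometry by the multiset of pairs \textup{(}length, divisibility\textup{)} of its primitive closed geodesics.
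\end{bigcor}

For comparison, the marked length spectrum, which determines any negatively curved surface \cite{Ota,Cro}, records the free homotopy class of each geodesic.

\begin{remark}
The hypotheses on the genus and on the dimension are necessary. In Section~\ref{sec:torus} we exhibit non-isometric tori with the same twisted spectra. In higher dimension, consider $\R/\Z\times N$ with $N$ closed and simply connected. Neither the germ of $\lambda$ nor the spectra of the homology covers near $0$ depend on the metric of $N$.
\end{remark}

\begin{remark}
Our proof gives no bound on the first $n$ which separates two given surfaces. We also do not know whether Corollary~\ref{cor:C} holds in variable negative curvature.
\end{remark}

\subsection{Outline of the paper}

The graph of $\lambda$ continues analytically to an irreducible hypersurface $\B_0$ in the space of complex twists and complex energies. At zero energy, $\B_0$ contains the space of holomorphic one-forms. In Section~\ref{sec:bloch} we follow this space up to a lattice of resonant points, indexed by $k\in\Lambda$. At each non-degenerate resonance, the tangent cone gives the modulus of the $k$-th Fourier coefficient of the area measure, pushed forward to the Jacobian. On flat tori, the relation between resonances and Fourier coefficients is classical (Bragg reflection), and so is the use of analytic continuation between bands; see \cite{KT,FKT,Kuc}.

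In Section~\ref{sec:fourier} we show that these moduli determine the area form. The method of stationary phase suffices when $g\ge3$. Its use at the critical points of harmonic functions is inspired by work on the Calder\'on problem \cite{Buk,GT}. In genus two we also need a gap theorem of Fabry type. The same analysis shows that $\B_0$ is invariant under $\Lambda$.

Section~\ref{sec:A} contains the proof of Theorem~\ref{thm:A}. In Section~\ref{sec:B} we turn a coincidence of unlabelled eigenvalues into a linear map $A$, and we deduce Theorem~\ref{thm:B}. Section~\ref{sec:torus} treats genus one.

\section{The Bloch variety and its resonances}\label{sec:bloch}

Until Section~\ref{sec:torus}, we assume that $g\ge2$.

\subsection{Complex twists}

We orient $S$, so that it becomes a Riemann surface. Let $\rho$ be the area form and let $a=\int_S\rho$. The complexification of $\harm$ splits into holomorphic and anti-holomorphic forms, $\harm_\C=\harm^{1,0}\oplus\harm^{0,1}$. The components of $\xi\in\harm$ are $\xi^\pm=\frac12(\xi\pm i*\xi)$, where $*$ is the Hodge operator. The complex bilinear form
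\[
Q(\omega,\eta)=\int_S\omega\wedge*\eta
\]
is symmetric and positive definite on $\harm$, where it defines the norm $|\cdot|$. The subspaces $\harm^{1,0}$ and $\harm^{0,1}$ are maximal isotropic. Since the intersection form is unimodular and $*^2=-1$, we have
\begin{equation}\label{eq:lattice}
\text{$\Lambda$ has covolume $1$, and its $Q$-dual lattice is $*\Lambda$.}
\end{equation}

For $\omega\in\harm_\C$, define an operator from functions to two-forms by
\begin{equation}\label{eq:L}
L_\omega f=-\dd_\omega*\dd_\omega f=-\dd*\dd f-4\pi i\,\dd f\wedge*\omega+4\pi^2f\,\omega\wedge*\omega .
\end{equation}
It depends only on the conformal structure, and $\Delta_\omega=\rho^{-1}L_\omega$ extends our earlier definition to complex $\omega$. By Stokes' theorem,
\begin{equation}\label{eq:bilinear}
\int_S h\,L_\omega f=\int_S\dd_\omega f\wedge*\dd_{-\omega}h ,
\end{equation}
so the transpose of $L_\omega$ is $L_{-\omega}$.

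For small $\omega\in\harm_\C$, the operator $\Delta_\omega$ has exactly one eigenvalue near $0$, which is simple and holomorphic in $\omega$ \cite[Chapter~VII]{Kat}. We still denote it by $\lambda(\omega)$. It is even, by transposition. The term of \eqref{eq:L} which is linear in $\omega$ kills the constants, so
\begin{equation}\label{eq:hess}
\lambda(\omega)=\frac{4\pi^2}{a}\,Q(\omega,\omega)+O(|\omega|^4).
\end{equation}

Let $J=\harm^*/\Lambda^*$ be the Jacobian, where $\Lambda^*\subset\harm^*$ is the dual lattice. A base point $x_0$ defines the Abel--Jacobi embedding $u\colon S\to J$, with $u(x)=(\omega\mapsto\int_{x_0}^x\omega)$. For $k\in\Lambda$ and a smooth two-form $\nu$, we set
\[
e_k(x)=\exp\Big(2\pi i\int_{x_0}^xk\Big),\qquad \widehat\nu(k)=\int_Se_k\,\nu .
\]
These are the Fourier coefficients of the measure $u_*\nu$ on $J$. Their moduli do not depend on $x_0$. Since $\dd e_k=2\pi i\,e_k\,k$, we have
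\begin{equation}\label{eq:gauge}
L_{\omega+k}=e_{-k}\,L_\omega\,e_k .
\end{equation}

\subsection{The Bloch variety}

The \emph{Bloch variety} of $S$ is
\[
\B=\{(\omega,z)\in\harm_\C\times\C:\ \ker(L_\omega-z\rho)\ne0\}.
\]
The operators $L_\omega-z\rho$ form a holomorphic Fredholm family of index zero. At a point of $\B$, choose bases $(f_s)$ of the kernel and $(h_r)$ of the kernel of the transpose. Taking a Schur complement, we obtain a holomorphic square matrix $E$ such that, near this point, $\B=\{\det E=0\}$ and
\begin{equation}\label{eq:schur}
E_{rs}(\omega,z)=\int_Sh_r\,(L_\omega-z\rho)f_s+\text{terms of order at least two}.
\end{equation}
Each $\Delta_\omega$ has discrete spectrum, so $\B$ is an analytic hypersurface. Near the origin it is the graph of $\lambda$. We denote by $\B_0$ the irreducible component of $\B$ which contains this graph.

We use two standard facts \cite{Chi}: the regular part of an irreducible analytic set is connected, and two irreducible analytic sets with a common non-empty germ are equal. In particular, \emph{the germ of $\lambda$ determines $\B_0$}.

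We let $\harm$ act on $\harm_\C\times\C$ by translation in the first factor.

\begin{lemma}\label{lem:basic}
\begin{enumerate}
\item $\B$ is invariant under $\Lambda$.
\item If $\omega\in\harm$ and $(\omega,0)\in\B$, then $\omega\in\Lambda$.
\item $\B_0$ contains $\harm^{1,0}\times\{0\}$ and $\harm^{0,1}\times\{0\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from \eqref{eq:gauge}. If $\omega$ is real and $L_\omega f=0$, then $\dd_\omega f=0$. Thus $f$ is a multiple of $\exp(-2\pi i\int\omega)$, which gives (2). If $\omega$ has pure type, then $\omega\wedge*\omega=0$ and so $L_\omega1=0$. The two subspaces in (3) therefore lie in $\B_0$ near the origin, hence everywhere by the identity theorem.
\end{proof}

\subsection{Resonant points}

Let $k\in\Lambda\setminus\{0\}$. Since $k^+=k-k^-$, the subspaces $\harm^{1,0}$ and $k+\harm^{0,1}$ meet at $k^+$. By \eqref{eq:gauge},
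\[
1,\ e_{-k}\in\ker L_{k^+},\qquad 1,\ e_k\in\ker L_{-k^+}.
\]
We say that $k$ is \emph{regular} if $\dim\ker L_{k^+}=2$. This notion depends only on the conformal structure.

Fix a basis $\alpha_1,\dots,\alpha_g$ of $\harm^{1,0}$, and define
\[
M(k)=\Big(i\int_Se_k\,\alpha_r\wedge\overline{\alpha_s}\Big)_{r,s},\qquad D(k)=\tr\adj M(k).
\]
Thus $D(k)$ is the sum of the principal minors of order $g-1$ of $M(k)$.

\begin{lemma}\label{lem:regular}
If $k\ne0$ and $D(k)\ne0$, then $k$ is regular.
\end{lemma}

\begin{proof}
We have $\dd_{k^+}=e_{-k}\,\partial\,e_k+\bar\partial$ and $\dd_{k^+}^2=0$. Therefore
\[
L_{k^+}f=-2i\,e_{-k}\,\partial(e_k\,\bar\partial f).
\]
So $L_{k^+}f=0$ if and only if $\bar\partial f=e_{-k}\,\overline\alpha$ for some $\alpha\in\harm^{1,0}$. Given $\alpha$, this equation is solvable if and only if $\int e_{-k}\,\beta\wedge\overline\alpha=0$ for all $\beta\in\harm^{1,0}$, and the solution is unique up to a constant. As $M(-k)=M(k)^*$, we get
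\[
\dim\ker L_{k^+}=1+g-\operatorname{rank}M(k).
\]
If $D(k)\ne0$, the rank is at least $g-1$.
\end{proof}

The next computation is the basis of the paper.

\begin{proposition}\label{prop:cone}
Let $k$ be regular. Near $(k^+,0)$, in the coordinates $(k^++\eta,z)$, the variety $\B$ is the zero set of a holomorphic function whose Taylor series starts with the quadratic form
\[
q_k(\eta,z)=\big(az-8\pi^2Q(k^+,\eta)\big)\big(az+8\pi^2Q(k^-,\eta)\big)-|\widehat\rho(k)|^2z^2 .
\]
If $\widehat\rho(k)\ne0$, this function is irreducible in the ring of germs.
\end{proposition}

\begin{proof}
We apply \eqref{eq:schur} with $(f_1,f_2)=(1,e_{-k})$ and $(h_1,h_2)=(1,e_k)$. By \eqref{eq:bilinear}, the derivative of $\int h_rL_\omega f_s$ at $\omega=k^+$ in the direction $\eta$ is
\[
2\pi i\int_S\psi_{rs}\wedge*\eta,\qquad\text{where }\ \psi_{rs}=f_s\,\dd_{-k^+}h_r-h_r\,\dd_{k^+}f_s .
\]
We have $\dd_{\pm k^+}1=\pm2\pi i\,k^+$ and $\dd_{\pm k^+}e_{\mp k}=\mp2\pi i\,e_{\mp k}\,k^-$. Using $k^+-k^-=i*k$, we find
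\begin{align*}
\psi_{11}&=-4\pi i\,k^+,&\psi_{12}&=2\pi\,e_{-k}*k,\\
\psi_{21}&=2\pi\,e_k*k,&\psi_{22}&=4\pi i\,k^- .
\end{align*}
The off-diagonal derivatives vanish. Indeed, $*k\wedge*\eta=k\wedge\eta$, the forms $e_{\pm k}\,k$ are exact, and $\eta$ is closed. The linear part of $E$ is therefore
\[
\begin{pmatrix}
8\pi^2Q(k^+,\eta)-az&-\widehat\rho(-k)\,z\\
-\widehat\rho(k)\,z&-8\pi^2Q(k^-,\eta)-az
\end{pmatrix},
\]
whose determinant is $q_k$.

The linear forms $Q(k^+,\eta)$, $Q(k^-,\eta)$ and $z$ are independent. If $\widehat\rho(k)\neq0$, then $q_k$ has rank $3$ and is irreducible. Hence $\det E$ is irreducible as well.
\end{proof}

\begin{corollary}\label{cor:bragg}
Let $k$ be regular.
\begin{enumerate}
\item If $\widehat\rho(k)\ne0$, then $\B_0+k=\B_0$.
\item Let $\rho'$ be the area form of a second metric in the same conformal class. If $\lambda'=\lambda$ near $0$, then $|\widehat{\rho'}(k)|=|\widehat\rho(k)|$.
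\end{enumerate}
\end{corollary}

\begin{proof}
By Lemma~\ref{lem:basic}, both $\B_0$ and $\B_0+k$ are components of $\B$ passing through $(k^+,0)$. If $\widehat\rho(k)\ne0$, the germ of $\B$ at this point is irreducible. It is then the germ of each of the two components, and (1) follows.

In (2), we have $a'=a$ by \eqref{eq:hess}, and $\B_0'=\B_0$. There is nothing to prove if both coefficients vanish, so by symmetry we may assume that $\widehat\rho(k)\ne0$. The germ of $\B$ at $(k^+,0)$ is then that of $\B_0$, and it is contained in $\B'$. By the Nullstellensatz, $\det E$ divides $\det E'$. Thus $q'_k$ is a constant multiple of $q_k$. Setting $z=0$ shows that the constant is $1$, and the claim follows from the coefficients of $z^2$.
\end{proof}

\section{Fourier coefficients on the Jacobian}\label{sec:fourier}

We now choose the base point. If $S$ is hyperelliptic, with involution $\sigma$, we take $x_0$ to be fixed by $\sigma$. Since $\sigma^*=-1$ on $\harm$, this gives $e_k\circ\sigma=\overline{e_k}$.

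If $S$ is not hyperelliptic, let $\kappa\in J$ be the sum of the points $u(p)$ over the zeros $p$ of a non-zero holomorphic form. By Abel's theorem, $\kappa$ does not depend on the form. Moving the base point to $x_1$ subtracts $(2g-2)u(x_1)$ from $\kappa$. We may therefore choose $x_0$ so that $\kappa$ has infinite order.

\subsection{A stationary phase estimate}

Let $\xi\in\harm$ be a unit vector such that $\xi^+$ has simple zeros. Such vectors are open and dense in the unit sphere. Let $Z$ be the set of the $2g-2$ zeros of $\xi$. Each $p\in Z$ continues to a zero $p(k)$ of every $k$ in a conic neighbourhood of $\xi$. For $k\in\Lambda$ in this cone, set
\[
X(k)=(X_p(k))_{p\in Z},\qquad X_p(k)=e_k(p(k)).
\]
The vector $X(k)$ belongs to the connected torus
\[
T_\xi=\begin{cases}
U(1)^Z&\text{if $S$ is not hyperelliptic,}\\
\{X\in U(1)^Z:\ X_{\sigma p}=\overline{X_p}\}&\text{if $S$ is hyperelliptic.}
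\end{cases}
\]
In the second case no point of $Z$ is fixed by $\sigma$, because the zeros are simple. For $j\in\Lambda$, the vector $\mathbf e_j=(e_j(p))_{p\in Z}$ also belongs to $T_\xi$.

In oriented coordinates near $p\in Z$, write $\xi=\dd\varphi$ and $\nu=h\,\dd x\wedge\dd y$, and put
\[
\nu[p]=h(p)\,|\det\varphi''(p)|^{-1/2}.
\]
This number does not depend on the coordinates. In the hyperelliptic case, $\nu[\sigma p]=(\sigma^*\nu)[p]$. We say that a sequence $k_n\in\Lambda$ \emph{escapes along $\xi$} if $|k_n|\to\infty$ and $k_n/|k_n|\to\xi$.

\begin{lemma}\label{lem:sp}
Assume that $k_n$ escapes along $\xi$ and that $X(k_n)\to X$. Then, for every smooth two-form $\nu$,
\[
|k_n|\,\widehat\nu(k_n)\to\Phi_\nu(X):=\sum_{p\in Z}X_p\,\nu[p].
\]
Moreover, $X(k_n+j)\to X\mathbf e_j$ for every $j\in\Lambda$.
\end{lemma}

\begin{proof}
Locally, $e_k=\exp(2\pi i|k|\varphi_k)$, where $\varphi_k$ is a primitive of $k/|k|$. As $\varphi_k$ is harmonic, its critical points are saddles, and the Hessian has signature zero. The first claim follows from a partition of unity and the stationary phase formula with parameters \cite[Theorems~7.7.1 and~7.7.6]{Hor}.

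For the second claim, fix a path from $x_0$ to $p$. The function $k\mapsto\int_{x_0}^{p(k)}k$ is smooth on a conic neighbourhood of $\xi$ in $\harm$. Since $k$ vanishes at $p(k)$, its derivative in the direction $j$ is $\int_{x_0}^{p(k)}j$. This converges to $\int_{x_0}^pj$, uniformly on the segment from $k_n$ to $k_n+j$.
\end{proof}

\begin{lemma}\label{lem:generic}
There is a dense set of unit vectors $\xi$, which we call \emph{generic}, with the following property. The zeros of $\xi^+$ are simple, and every $X\in T_\xi$ is the limit of $X(k_n)$ for some sequence $k_n\in2\Lambda$ escaping along $\xi$.
\end{lemma}

\begin{proof}
The set of these limits is closed and non-empty. By Lemma~\ref{lem:sp}, it is invariant under multiplication by $\mathbf e_j$ for $j\in2\Lambda$. It suffices to make these elements dense in $T_\xi$. By Kronecker's theorem, this holds if the points $u(p)\in J$ are independent over $\Z$. Here $p$ runs over $Z$, or over one point of each pair $\{p,\sigma p\}$ in the hyperelliptic case.

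Let $\theta=\xi^+$ vary in a small ball of forms with simple zeros. A relation $\sum m_p\,u(p)=0$ is an analytic condition on $\theta$. By Baire's theorem, it is enough to show that no non-trivial relation holds on the whole ball.

If $S$ is the hyperelliptic curve $y^2=R(x)$, then $\theta=P(x)\,\dd x/y$, where $P$ is an arbitrary polynomial of degree at most $g-1$. The $g-1$ pairs of zeros move independently and $u$ is injective, so the claim is clear.

Assume that $S$ is not hyperelliptic and that a relation holds on the ball. If we vary $\theta$ in the direction $\alpha\in\harm^{1,0}$, then in a local coordinate the zero $p$ moves with velocity $-\alpha(p)/\theta'(p)$. Differentiating the relation, we obtain
\[
\sum_{p\in Z}m_p\Res_p(\alpha\beta/\theta)=0\qquad\text{for all }\alpha,\beta\in\harm^{1,0}.
\]
By Max Noether's theorem \cite[Chapter~III, \S2]{ACGH}, the products $\alpha\beta$ span the holomorphic quadratic differentials. Hence the forms $\alpha\beta/\theta$ span the meromorphic one-forms with at most simple poles in $Z$. The residues of such forms are constrained only to have sum zero. Thus all $m_p$ are equal to one integer $m$. Then $m\kappa=0$, so $m=0$.
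\end{proof}

For $X\in T_\xi$, let $M_\xi(X)$ be the matrix with entries $\Phi_{i\alpha_r\wedge\overline{\alpha_s}}(X)$, and let $D_\xi=\tr\adj M_\xi$. This is a trigonometric polynomial on $T_\xi$.

\begin{lemma}\label{lem:D}
We have $D_\xi(1)>0$. If $k_n$ escapes along $\xi$, $X(k_n)\to X$ and $D_\xi(X)\ne0$, then $k_n$ is regular for all large $n$.
\end{lemma}

\begin{proof}
The matrix $M_\xi(1)$ represents the non-negative Hermitian form $\alpha\mapsto\sum_p(i\alpha\wedge\overline\alpha)[p]$ on $\harm^{1,0}$. Its kernel consists of the forms vanishing on $Z$, that is, of the multiples of $\xi^+$. So it has rank $g-1$, and $D_\xi(1)$ is the product of its positive eigenvalues. By Lemma~\ref{lem:sp}, $|k_n|^{g-1}D(k_n)\to D_\xi(X)$, and Lemma~\ref{lem:regular} gives the second claim.
\end{proof}

\subsection{Periodicity of the first component}

\begin{proposition}\label{prop:periodic}
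\begin{enumerate}
\item The directions of the regular elements of $2\Lambda$ are dense in the unit sphere of $\harm$.
\item A vector $\omega\in\harm$ satisfies $\B_0+\omega=\B_0$ if and only if $\omega\in\Lambda$.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (1) follows from Lemmas~\ref{lem:generic} and~\ref{lem:D} with $X=1$.

If $\B_0+\omega=\B_0$, then $(\omega,0)\in\B$, and $\omega\in\Lambda$ by Lemma~\ref{lem:basic}. Conversely, let $j\in\Lambda$ and fix a generic $\xi$. The trigonometric polynomial $G=D_\xi\Phi_\rho$ is positive at $1$. As $T_\xi$ is connected, there is $X\in T_\xi$ with $G(X)G(X\mathbf e_j)\ne0$. Choose $k_n$ escaping along $\xi$ with $X(k_n)\to X$. For large $n$, both $k_n$ and $k_n+j$ are regular, and $\widehat\rho$ vanishes at neither. By Corollary~\ref{cor:bragg}, both preserve $\B_0$, and so does their difference $j$.
\end{proof}

\subsection{Recovering the area form}

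\begin{proposition}\label{prop:phase}
Let $\rho$ and $\rho'$ be smooth positive two-forms on the Riemann surface $S$ such that $|\widehat\rho(k)|=|\widehat{\rho'}(k)|$ for all regular $k$. Then either $\rho'=\rho$, or $S$ is hyperelliptic and $\rho'=\sigma^*\rho$.
\end{proposition}

\begin{proof}
Let $\xi$ be generic. By Lemmas~\ref{lem:sp}--\ref{lem:D}, the identity
\begin{equation}\label{eq:moduli}
|\Phi_\rho(X)|^2=|\Phi_{\rho'}(X)|^2
\end{equation}
holds on the dense set $\{D_\xi\ne0\}$, hence on all of $T_\xi$.

Every point of $S$ is a zero of some non-zero holomorphic form. If $g\ge3$, any two points are zeros of a common one. By Hurwitz's theorem, the zeros of the generic forms are therefore dense in $S$, and when $g\ge3$ their pairs of zeros are dense in $S\times S$.

Suppose first that $S$ is not hyperelliptic. Comparing coefficients in \eqref{eq:moduli}, we get $\rho[p]\rho[q]=\rho'[p]\rho'[q]$ for all distinct $p,q\in Z$. These numbers are positive and $Z$ has at least three points, so $\rho[p]=\rho'[p]$ for all $p\in Z$. By density, $\rho=\rho'$.

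Suppose now that $S$ is hyperelliptic. Write $\rho=\rho_++\rho_-$ with $\sigma^*\rho_\pm=\pm\rho_\pm$, and similarly for $\rho'$. We must show that $\rho'_+=\rho_+$ and $\rho'_-=\pm\rho_-$. Let $p_1,\dots,p_{g-1}$ represent the pairs in $Z$, and put $X_{p_r}=e^{it_r}$. Then
\[
\tfrac14|\Phi_\rho(X)|^2=\Big(\sum_r\rho_+[p_r]\cos t_r\Big)^2+\Big(\sum_r\rho_-[p_r]\sin t_r\Big)^2 .
\]
If $g\ge3$, we compare the coefficients of $\cos t_1\cos t_2$ and of $\sin t_1\sin t_2$. This gives $\rho_\pm\otimes\rho_\pm=\rho'_\pm\otimes\rho'_\pm$ at $(p_1,p_2)$, hence on $S\times S$. So each of $\rho'_+$ and $\rho'_-$ equals its counterpart up to a global sign. Since $\rho_+$ and $\rho_+'$ are positive, we are done.

If $g=2$, the values $t_1=0$ and $t_1=\pi/2$ show that $\rho'_+=\rho_+$ and that, at each point, one of the forms
\[
b=\rho_--\rho_-',\qquad c=\rho_-+\rho_-'
\]
vanishes. Real even forms have real Fourier coefficients, and real odd forms have imaginary ones. The hypothesis thus becomes $\widehat b(k)\,\widehat c(k)=0$ for all regular $k$. Lemma~\ref{lem:gap} below completes the proof.
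\end{proof}

\subsection{A gap argument in genus two}

We use two facts about the analytic wave front set $WF_A(\beta)$ of a periodic measure $\beta$ on a Euclidean space.

\begin{itemize}
\item[(W1)] Suppose that the integral
\[
\int e^{2\pi it\langle\eta,y'-y\rangle-\pi t|y'-y|^2}\,\dd\beta(y')
\]
decays exponentially as $t\to+\infty$, uniformly for $(y,\eta)$ near $(y_0,\eta_0)$. Then $(y_0,-\eta_0)\notin WF_A(\beta)$. This is the Bros--Iagolnitzer criterion; see \cite{Bon,Sjo}.
\item[(W2)] Suppose that the restriction to $\supp\beta$ of a smooth real function $H$ has a local maximum at $y_0\in\supp\beta$, and that $\dd H(y_0)\ne0$. Then $(y_0,\pm\dd H(y_0))\in WF_A(\beta)$. See \cite[Theorems~8.5.6 and~8.5.6$'$]{Hor}.
\end{itemize}

\begin{lemma}\label{lem:gap}
Let $g=2$, and let $b,c$ be smooth real two-forms which are odd under $\sigma$. Assume that at each point one of them vanishes, and that $\widehat b(k)\,\widehat c(k)=0$ for all regular $k$. Then $b=0$ or $c=0$.
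\end{lemma}

\begin{proof}
Assume that neither form is zero. For $j\ne0$, the set $\{e_j=1\}$ has measure zero. So we can choose $p$ with $c(p)\ne0$ and $e_j(p)\ne1$ for all $j\in\Lambda\setminus\{0\}$. An odd two-form vanishes at the fixed points of $\sigma$, hence $\sigma p\ne p$. The form $b$ vanishes near $p$ and near $\sigma p$.

The harmonic forms vanishing at $p$ make up a real plane. Let $K$ be its unit circle. Each $\xi\in K$ has simple zeros at $p$ and $\sigma p$, and no other zeros.

\smallskip
\emph{Step 1: the spectrum of $b$ has large gaps in the directions of $K$.} Let $\mathcal E=\{k\in\Lambda:\widehat b(k)\ne0\}$ and
\[
\mathcal C_\delta=\{k\in\harm:\ |k|\ge1/\delta,\ \dist(k/|k|,K)\le\delta\}.
\]
We claim that for every $R$ there is $\delta\in(0,1)$ such that distinct points of $\mathcal E\cap\mathcal C_\delta$ are at distance at least $R$.

Otherwise, there are $j\ne0$ and a sequence $k_n$ escaping along some $\xi\in K$ such that $k_n$ and $k_n+j$ belong to $\mathcal E$. We may assume that $X_p(k_n)$ converges to some $\zeta\in U(1)$. In genus two we have $D=\widehat\mu$, where $\mu=i(\alpha_1\wedge\overline{\alpha_1}+\alpha_2\wedge\overline{\alpha_2})$ is positive and even. By Lemma~\ref{lem:regular} and the hypothesis, $\widehat\mu\,\widehat c$ vanishes on $\mathcal E\setminus\{0\}$. Lemma~\ref{lem:sp} then gives
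\[
(\zeta+\overline\zeta)(\zeta-\overline\zeta)\,\mu[p]\,c[p]=0,
\]
that is, $\zeta^4=1$. The sequence $k_n+j$ gives in the same way $(\zeta e_j(p))^4=1$. Hence $e_{4j}(p)=1$, contrary to the choice of $p$.

\smallskip
\emph{Step 2: analyticity in the directions of $K$.} Choose a smooth function $\psi\ge0$ on $J$, with integral $1$, whose support is disjoint from the curve $u(S)$. Choose $R$ such that its Fourier coefficients satisfy $\sum_{|j|\ge R}|\widehat\psi(j)|\le\frac12$, and take $\delta$ from Step~1. Expanding the square, we get the following inequality of Ingham type \cite{Ing}, for any summable sequence $(w_k)$ supported in $\mathcal E\cap\mathcal C_\delta$:
\begin{equation}\label{eq:ingham}
\frac12\sum_k|w_k|^2\le\int_J\psi(y)\,\Big|\sum_kw_k\,e^{-2\pi i\langle k,y\rangle}\Big|^2\dd y .
\end{equation}

Let $\beta$ be the periodic lift of $u_*b$ to $\harm^*\simeq\R^4$. Using its Fourier series and \eqref{eq:lattice}, we have for $t\ge1$ and $\eta\in\harm$
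\begin{align*}
W_{t,\eta}(y)&:=t^2\int e^{2\pi it\langle\eta,y'-y\rangle-\pi t|y'-y|^2}\,\dd\beta(y')\\
&\phantom{:}=\sum_{k\in\mathcal E}e^{-\pi|k-t\eta|^2/t}\;\widehat b(k)\,e^{-2\pi i\langle k,y\rangle}.
\end{align*}
We restrict $\eta$ to the $\delta/10$-neighbourhood of $K$. All estimates below are uniform in $\eta$, as $t\to\infty$.

The integral shows that $W_{t,\eta}$ is exponentially small on $\supp\psi$. Since $\widehat b$ is bounded, the terms of the series with $|k-t\eta|\ge\delta t/10$ have an exponentially small sum at every point. There are $O(t^4)$ remaining terms, and for large $t$ their frequencies lie in $\mathcal E\cap\mathcal C_\delta$. Their sum is exponentially small on $\supp\psi$, so by \eqref{eq:ingham} each of them is exponentially small. Thus $W_{t,\eta}$ is exponentially small on all of $J$. Since $K=-K$, (W1) gives
\begin{equation}\label{eq:wf}
WF_A(\beta)\cap(\harm^*\times K)=\emptyset .
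\end{equation}

\smallskip
\emph{Step 3: conclusion.} The support of $b$ is a non-empty proper closed subset of $S$. Touching it from outside with a small disc, we find a point $x\in\supp b$ and a smooth function $h$ near $x$ such that $\dd h(x)\ne0$ and $h\le h(x)$ on $\supp b$.

Since $x\ne p,\sigma p$, evaluation at $x$ maps the plane spanned by $K$ onto $T_x^*S$. After multiplying $h$ by a positive constant, we have $\dd h(x)=\eta(x)$ for some $\eta\in K$. The embedding $u$ pulls back the constant covector $\eta$ on $J$ to the form $\eta$ on $S$. Hence $h\circ u^{-1}$ extends to a smooth function $H$ near $u(x)$ with $\dd H(u(x))=\eta$. Now (W2) contradicts \eqref{eq:wf}.
\end{proof}

\section{Proof of Theorem~\ref{thm:A}}\label{sec:A}

We use $A$ to identify $\harm$ with $\harm'$. The functions $\lambda$ and $\lambda'$ then agree on a complex neighbourhood of $0$, so $\B_0=\B_0'$.

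\subsection{The lattice and the area}

Proposition~\ref{prop:periodic}(2) gives $\Lambda=\Lambda'$. By \eqref{eq:hess}, we have $Q/a=Q'/a'$. The lattice has covolume $1$ for both $Q$ and $Q'$, so $a=a'$ and $Q=Q'$. By \eqref{eq:lattice}, it follows that $*\Lambda=*'\Lambda$.

\subsection{The complex structure}

Let $k\in2\Lambda$ be regular for $S$. There is $l\in2\Lambda$ with $*k=*'l$, and then
\[
k^+=\tfrac12(l+i*'l)+\tfrac12(k-l)\in\harm'^{\,1,0}+\Lambda .
\]
The set $\B_0=\B_0'$ is invariant under $\Lambda$ and contains $\harm'^{\,1,0}\times\{0\}$. So it contains $(k^++\harm'^{\,1,0})\times\{0\}$. By Proposition~\ref{prop:cone}, applied to $S$,
\[
Q(k^+,\eta)\,Q(k^-,\eta)=0\qquad\text{for all }\eta\in\harm'^{\,1,0}.
\]
One of the two factors vanishes identically. Since $\harm'^{\,1,0}$ is its own $Q$-orthogonal, it contains $k^+$ or $k^-$. This means that $*'k=\pm*k$.

By Proposition~\ref{prop:periodic}(1), the two subspaces $\ker(*'\mp*)$ cover $\harm$, so one of them is $\harm$. Reversing the orientation of $S'$ if necessary, we may assume that $*'=*$. The intersection form is $-Q(\cdot,*\,\cdot)$, so the intersection forms of $S$ and $S'$ agree too.

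\subsection{The metric}

We have shown that $A$ preserves the lattices, the complex structures and the intersection forms. It therefore induces an isomorphism of principally polarized Jacobians. By the precise form of Torelli's theorem \cite[Theorem~12.1]{Mil}, any such isomorphism is induced, up to sign, by an isomorphism of the curves. So there is a biholomorphism $F\colon S'\to S$ with $F^*=\pm A$.

Transport the metric of $S'$ to $S$ by $F$. We obtain a metric conformal to that of $S$, whose area form we denote by $\rho'$. Its first band function is $\omega\mapsto\lambda'(\pm A\omega)$, which equals $\lambda$ near $0$. By Corollary~\ref{cor:bragg}(2) and Proposition~\ref{prop:phase}, either $\rho'=\rho$, or $S$ is hyperelliptic and $\rho'=\sigma^*\rho$. Accordingly, $F$ or $\sigma\circ F$ is conformal and preserves area, so it is an isometry. In both cases it acts on cohomology by $\pm A$.\qed

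\section{Proof of Theorem~\ref{thm:B}}\label{sec:B}

Write the Taylor series of $\lambda$ as $\sum_{m\ge2}P_m$, where $P_m$ is a homogeneous polynomial of degree $m$ on $\harm_\C$.

\subsection{Two lemmas on the Taylor polynomials}

\begin{lemma}\label{lem:match}
Under the assumptions of Theorem~\ref{thm:B}, for every $k\in\Lambda$ there is $k'\in\Lambda'$ such that $P_m(k)=P'_m(k')$ for all $m$. The same holds with $S$ and $S'$ exchanged.
\end{lemma}

\begin{proof}
Let $n\to\infty$ along the sequence in the theorem. By \eqref{eq:cover}, the number $\lambda(k/n)=O(n^{-2})$ is eventually an eigenvalue of $\Delta'_{l_n/n}$ for some $l_n\in\Lambda'$.

The torus $\harm'/\Lambda'$ is compact, and $0$ is an eigenvalue only at its origin, where it is simple. After changing $l_n$ modulo $n\Lambda'$, we thus have $l_n/n\to0$ and $\lambda(k/n)=\lambda'(l_n/n)$ for large $n$. By \eqref{eq:hess}, the sequence $l_n$ is bounded, so it takes some value $k'$ infinitely often. The analytic functions $t\mapsto\lambda(tk)$ and $t\mapsto\lambda'(tk')$ agree on a sequence tending to $0$. Hence they have the same Taylor series.
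\end{proof}

The next lemma fails for a flat torus, where $\lambda=P_2$ near $0$. It is a consequence of the periodicity of $\B_0$.

\begin{lemma}\label{lem:rank}
For all large $N$, the differential of the polynomial map $(P_2,\dots,P_N)$ has rank $2g$ on a non-empty Zariski open subset of $\harm_\C$.
\end{lemma}

\begin{proof}
Otherwise, the differentials $\dd P_m$, for $m\ge2$, span a space of dimension less than $2g$ over the field of rational functions. Then there is a non-zero polynomial vector field $v$ on $\harm_\C$ which annihilates every $P_m$, and therefore $\lambda$.

The field $(v,0)$ is tangent to $\B_0$ near the origin. The regular part of $\B_0$ is connected, so the field is tangent to it everywhere. By Proposition~\ref{prop:periodic}, for each $k\in\Lambda$ the set $\B_0$ is the graph of $\lambda(\,\cdot-k)$ near $(k,0)$. Consequently,
\[
\dd\lambda(\omega)\big(v(\omega+k)\big)=0\qquad\text{for all small $\omega$ and all }k\in\Lambda .
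\]
The left-hand side is a polynomial in $k$, so the identity holds for all $k\in\harm_\C$. Thus $\dd\lambda(\omega)$ annihilates every value of $v$, for all small $\omega$. This is impossible, because the Hessian of $\lambda$ at $0$ is non-degenerate.
\end{proof}

\subsection{A linear correspondence}

Consider the algebraic cone
\[
\mathcal X=\{(x,y)\in\harm_\C\times\harm'_\C:\ P_m(x)=P'_m(y)\text{ for all }m\}.
\]
Choose $N$ so large that the equations with $m\le N$ define $\mathcal X$, and that Lemma~\ref{lem:rank} applies to both $P=(P_m)_{m\le N}$ and $P'=(P'_m)_{m\le N}$. By Lemma~\ref{lem:match}, we have $P(\Lambda)=P'(\Lambda')$. The Zariski closures of these sets have dimensions $2g$ and $2g'$, so $g=g'$.

Let $Y\subset\harm'_\C$ be the proper subvariety where $P'$ is not an immersion. Its image $P'(Y)$ has dimension less than $2g$. So there is a non-empty Zariski open set $U\subset\harm_\C$ with $P(U)\cap P'(Y)=\emptyset$. The fibres of $\mathcal X$ over $U$ are discrete algebraic sets, hence finite. After shrinking $U$, the projection of $\mathcal X$ is a finite unramified covering over $U$.

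Take an open ball $\Omega$ of the real space $\harm$ contained in $U$. Over $\Omega$, the set $\mathcal X$ is a finite union of graphs of real analytic maps $\Omega\to\harm'_\C$. After shrinking $\Omega$, each of these maps either takes all its values in $\harm'$ or takes none there. Let $\phi_1,\dots,\phi_r$ be the maps of the first kind. Since $\mathcal X$ is a cone, Lemma~\ref{lem:match} gives the following property:
\begin{equation}\label{eq:integral}
\text{if $k\in\Lambda$ and $k/n\in\Omega$, then $n\,\phi_i(k/n)\in\Lambda'$ for some $i$.}
\end{equation}

We claim that one of the $\phi_i$ is affine. We use divided differences, as in D\"orge's proof of Hilbert's irreducibility theorem \cite{Dor}. Fix $x\in\Omega$ and $j\in\Lambda$, and choose $k_n\in\Lambda$ with $k_n/n\to x$. Among the points $k_n+sj$, with $s=0,1,\dots,2r$, three have the same index $i$ in \eqref{eq:integral}. Along a subsequence, this index and the three values $s_1,s_2,s_3$ do not depend on $n$.

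The second divided difference of $s\mapsto n\,\phi_i((k_n+sj)/n)$ at $s_1,s_2,s_3$ equals
\[
\frac1{2n}\big(\phi_i''(x)(j,j)+o(1)\big).
\]
It also lies in a fixed lattice, namely $\Lambda'$ divided by $(s_1-s_2)(s_1-s_3)(s_2-s_3)$. Hence it vanishes for large $n$, and $\phi_i''(x)(j,j)=0$.

We have shown that the function
\[
(x,j)\mapsto\prod_{i=1}^r|\phi_i''(x)(j,j)|^2
\]
vanishes on $\Omega\times\Lambda$. It is polynomial in $j$, so it vanishes on $\Omega\times\harm$. Its factors are real analytic, so one of them vanishes identically. This proves the claim.

Write the affine map as $x\mapsto Ax+y_0$, with $A\colon\harm\to\harm'$ linear. For each $m$, the polynomial identity $P'_m(Ax+y_0)=P_m(x)$ holds on $\Omega$, hence everywhere. Its terms of degree $m$ give $P'_m\circ A=P_m$. The case $m=2$ shows that $A$ is injective, and so it is an isomorphism. Summing over $m$, we obtain $\lambda'\circ A=\lambda$ near $0$. By Theorem~\ref{thm:A}, the surfaces $S$ and $S'$ are isometric.\qed

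\subsection{Proof of Corollary~\ref{cor:C}}

By Huber's theorem \cite[Theorem~9.2.9]{Bus}, two closed orientable hyperbolic surfaces have the same length spectrum, with multiplicities, if and only if they are isospectral. In particular, two surfaces with the same pairs (length, divisibility) have the same area and the same genus $g$.

A primitive closed geodesic of length $\ell$ and divisibility $d$ has order $o=n/\gcd(n,d)$ in $H_1(S,\Z/n\Z)$. It is covered by $n^{2g}/o$ primitive closed geodesics of $S_n$, each of length $o\ell$, and all primitive closed geodesics of $S_n$ arise in this way. So $S_n$ and $S_n'$ have the same length spectrum for every $n$. They are therefore isospectral, and Theorem~\ref{thm:B} applies.\qed

\section{The case of genus one}\label{sec:torus}

The following example rests on a classical trace identity in $\mathrm{SL}_2$; see \cite{Hz}.

\begin{proposition}
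There are non-isometric smooth metrics on the two-torus such that $\Spec(\Delta_\omega)=\Spec(\Delta'_\omega)$ for all $\omega\in\harm$. Hence Theorems~\ref{thm:A} and~\ref{thm:B} fail in genus one.
\end{proposition}

\begin{proof}
Let $h\colon[0,1]\to[0,1)$ be a smooth function such that $\{h>0\}$ is an interval with closure in $(0,1)$. Assume that $h$ is not symmetric about the midpoint of this interval. Associate the profile $1+h$ to the letter $\mathsf a$ and the profile $1-h$ to the letter $\mathsf b$. Define $f_1$ and $f_2$ on $\R/6\Z$ by concatenating profiles according to the word $w=\mathsf{aababb}$ and to its reverse, respectively. On $\R/6\Z\times\R/\Z$, consider the metrics $f_r(x)(\dd x^2+\dd y^2)$, for $r=1,2$.

Let $\omega=s\,\dd x+t\,\dd y$. By separation of variables, $z$ is an eigenvalue of the twisted Laplacian if and only if, for some $m\in\Z$, the monodromy of
\[
-\varphi''+4\pi^2(t+m)^2\varphi=z\,f_r\,\varphi
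\]
has trace $2\cos(12\pi s)$. The two monodromies are obtained by evaluating a word and its reverse at the same pair of matrices $T_{\mathsf a},T_{\mathsf b}\in\mathrm{SL}_2(\C)$. The trace of a word is a polynomial in $\tr T_{\mathsf a}$, $\tr T_{\mathsf b}$ and $\tr T_{\mathsf a}T_{\mathsf b}$. Transposing both matrices leaves these three numbers unchanged, so a word and its reverse have the same trace. The twisted spectra therefore agree.

An isometry between the two metrics would be a conformal automorphism of the flat torus, hence a Euclidean motion. It would give $f_2(x)=f_1(\pm x+x_1)$ for some $x_1$. The minus sign is excluded by the asymmetry of $h$. The plus sign is excluded because the reverse of $w$ is not a cyclic permutation of $w$.
\end{proof}

\end{document}
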